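\documentclass[10pt]{amsart}
\usepackage{mathrsfs,amssymb,amsmath}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\length}{length}

\newtheorem{theorem}{Theorem}[section]
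\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Moduli of polynomial semistable objects via quiver representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct moduli spaces of semistable complexes by geometric invariant theory. For any polarised flat projective family over a Noetherian base, and any of Bayer's polynomial stability conditions attached to the polarisation, an integral functor embeds the stack of semistable objects as a closed substack of a stack of semistable quiver representations. The moduli space is therefore projective, in every dimension and characteristic, and also in the presence of strictly semistable objects. On three-folds, the DT/PT wall-crossing is a variation of GIT quotients in every rank.
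\end{abstract}

\maketitle

\section{Introduction}

Lo \cite[Theorem 1.1]{Lo2} proved that the PT-semistable objects of fixed Chern character on a polarised smooth projective three-fold in characteristic zero form a universally closed Artin stack of finite type, and that they form a proper algebraic space when all of them are stable. He also remarked on the lack of a method for applying geometric invariant theory (GIT) to such objects. This paper provides one. It works for singular schemes of any dimension, over any Noetherian base.

\begin{theorem}\label{main}
Let $S$ be a Noetherian scheme, $X\to S$ a flat projective morphism and $\OO(1)$ a relatively ample line bundle. Fix a polynomial stability condition as in Section \ref{sec-stab}, for instance PT-stability, and a numerical class $v$.
\begin{enumerate}
\item The semistable objects of class $v$ on the fibres of $X$ form an open substack $\MM$ of Lieblich's stack of complexes. It is of finite type and universally closed over $S$.
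\item After a surjective \'etale base change, there are a flat projective morphism $\pi:Y\to X$, an acyclic quiver $Q$, a representation $P$ of $Q$ in vector bundles on $Y$, an integer $h$ and a weight $w$, such that the functor
\[ E\longmapsto H^h(Y,P\otimes\pi^*E) \]
defines a closed immersion of $\MM$ into the stack of $w$-semistable representations of $Q$. The functor preserves stability and Jordan--H\"older filtrations. No base change is needed if $S$ is affine and lies over an infinite field.
\item The stack $\MM$ has an adequate moduli space $M$ that is projective over $S$. The geometric points of $M$ are the S-equivalence classes of semistable objects. If all semistable objects of class $v$ are stable, then $\MM\to M$ is a $\mathbb{G}_m$-gerbe.
\end{enumerate}
\end{theorem}

In characteristic zero, $M$ is a good moduli space. The stability condition may lie on a wall, and this leads to the following consequence.

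\begin{coro}\label{dtpt}
Let $X$ be a polarised smooth projective three-fold over an algebraically closed field of any characteristic, and let $v$ be a class of positive rank. The moduli space of Gieseker-semistable sheaves of class $v$ and that of PT-semistable objects of class $-v$, taken with the same real twist $U$, are GIT quotients of one affine scheme by one product of general linear groups. Their linearisations have the form $w\pm\ep w_0$, and both spaces map to the projective quotient defined by $w$.
\end{coro}

The proof is an induction on the dimension of the support. We sweep out $X$ by divisors parametrised by $\PP^1$. Applied to the restrictions of $E$, the functor given by induction produces a representation of a quiver in sheaves on $\PP^1$. Its sections in two consecutive degrees form a representation of a larger quiver. The main task is to follow the most destabilising subobjects through these steps. Openness of semistability and the termination of semistable reduction are then inherited from quivers.

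Our ample class is always that of a line bundle, up to a positive real factor. Bayer's definition also allows irrational ample classes, and we do not treat them.

\subsection{Related Work}

Polynomial stability is due to Bayer \cite{Bay}, and the related limit stability to Toda \cite{Tod}. Boundedness of PT-semistable objects was proved in \cite{Lo1}. Over $\mathbb{C}$, Pavel and Tajakka \cite{PaT} showed that Lo's moduli space is projective when rank and degree are coprime. In rank one, Stoppa and Thomas \cite{ST} realised the DT/PT wall-crossing in GIT. Jardim, Lo, Maciocia and Martinez \cite{JLMM} realised its higher-rank version as a Bridgeland wall-crossing on certain three-folds of Picard rank one.

Bridgeland stability conditions now exist on all projective families \cite{Li,LLL}, and have proper good moduli spaces in characteristic zero by \cite{AHH}. Over $\mathbb{C}$, Mizuno and Yoshida \cite{MY} and Nuer, Tajakka and Tirabassi \cite{NTT} proved that these spaces are projective, by showing that the Bayer--Macr\`i class is ample. We use none of these results. Theorem \ref{main} differs from them, and from \cite{PaT}, in giving a functorial GIT construction and in covering positive and mixed characteristic.

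Our model is the functorial construction of moduli of sheaves by \'Alvarez-C\'onsul and King \cite{AK}, and Lemma \ref{kronecker} is a variant of their argument. Building up stability one curve at a time is an idea of Liu \cite{Liu}, used in \cite{Li}. The bundles $\pi_*P$ are analogues of the supernatural bundles of Eisenbud and Schreyer \cite{ES}. Lemma \ref{robust} follows Bogomolov's approach to restriction theorems \cite[Section 7.3]{HL}, and Lemma \ref{kleiman} is a version of Kleiman's boundedness criterion. Elementary modifications go back to Langton, and were applied to PT-stability in \cite{Lo2}.

\subsection{Notation}

In Sections 2--4, $S$ is affine, and we replace $\OO(1)$ by a very ample power whenever convenient. An \emph{object} is an object of $D^b(X_k)$, for some algebraically closed field $k$ over $S$. Its dimension is that of its support. We write $\cH^i$ for cohomology sheaves and $\DD$ for Grothendieck duality.

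A collection of objects is \emph{bounded} if its members are geometric fibres of one relatively perfect complex over an $S$-scheme of finite type. Boundedness is preserved by cones of morphisms, cohomology sheaves, duals and the perverse truncations below, and hence by kernels and images. Indeed, one performs the operation at a generic point of the parameter scheme, spreads out by generic flatness, and uses Noetherian induction. All constants, including those implicit in $O(\cdot)$, are uniform in the field and in the member of a bounded collection.

Fix finitely many vector bundles of constant rank on $X$, including $\OO(1)$, and let $\Lambda\subset K_0(X)\otimes\RR$ be the subalgebra they generate. Classes of rank zero are nilpotent, so $\Lambda$ is finite-dimensional and contains $H=\log[\OO(1)]$. For $\alpha\in\Lambda$, put $\alpha(E)=\chi(\alpha\cdot E)$. The \emph{numerical class} of $E$ is the function $\alpha\mapsto\alpha(E)$. Put $a_j(E)=H^j(E)$, so that $\chi(E(t))=\sum a_j(E)t^j/j!$. The slope of a pure sheaf of dimension $j$ is $\mu=a_{j-1}/a_j$. If $F$ is a sheaf of dimension at most $j$ and $U\in\Lambda$, then
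\begin{equation}\label{lead}
(H^jU)(F)=\rk U\cdot a_j(F),\qquad (H^{j-1}U)(F)=\rk U\cdot a_{j-1}(F)+O(a_j(F)),
\end{equation}
and the error term is a linear function of the $j$-cycle of $F$.

A \emph{perversity} is a function $p:\ZZ_{\geq0}\to\ZZ$ with $p(j)-p(j+1)\in\{0,1\}$. Put
\[ \ep_j=(-1)^{p(j)-p(j+1)},\qquad \bar p(j)=-j-p(j),\qquad p'(j)=p(j+1). \]
We write $E\in D^{\leq p}$ if $\cH^i(E)_\xi=0$ for all points $\xi$ and all $i>p(\dim\xi)$. We write $E\in D^{\geq p}$ if the local cohomology $H^i_\xi(E)$ vanishes for $i<p(\dim\xi)$, or equivalently if $\DD E\in D^{\leq\bar p}$. These categories form a t-structure \cite{AB}, with heart $\cA^p$. At the $j$-dimensional points, a $j$-dimensional object of $\cA^p$ is a sheaf in degree $p(j)$. We need three further facts.
\begin{enumerate}
\item[(P1)] An object $E\in\cA^p$ has a subobject of dimension exactly $j$ if and only if $H^{p(j)}_\xi(E)\neq0$ for some $\xi$ of dimension $j$. (A socle element gives a map to $E$ from an ideal sheaf on $\overline{\{\xi\}}$ placed in degree $p(j)$; take its image.) Dually, $E$ has a quotient of dimension $j$ if and only if $\cH^{p(j)}(E)_\xi\neq0$ for some such $\xi$.
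\item[(P2)] If $q$ is a perversity with $p\leq q\leq p+1$, then every $E\in\cA^p$ has a unique subobject in $D^{\leq q-1}$ with quotient in $D^{\geq q}$. In particular, $E$ has a largest subobject of dimension at most $j$ if $\ep_j=1$, and a largest such quotient if $\ep_j=-1$.
\item[(P3)] For a section of $\OO(m)$ with zero scheme $D$, let $E_D$ be the cone of $E(-m)\to E$. Suppose $D$ contains no irreducible component of the support of any $\cH^i(E)$ or $\cH^i(\DD E)$. Then $E\in D^{\leq p}$ implies $E_D\in D^{\leq p'}$, and $E\in D^{\geq p}$ implies $E_D\in D^{\geq p'}$. If $D$ contains no such component of positive dimension, the same holds away from finitely many points.
\end{enumerate}

We also use the following results on sheaves, which hold in all characteristics.
\begin{enumerate}
\item[(G)] In a bounded collection of $j$-dimensional sheaves, the pure $j$-dimensional quotients with slope bounded above are bounded \cite[Lemma 1.7.9]{HL}.
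\item[(L1)] Slope-semistable torsion-free sheaves on $\PP^j$ satisfy Bogomolov's inequality. In positive characteristic they are strongly semistable \cite{MR}, so that \cite[Theorem 3.2]{La1} applies.
\item[(L2)] The reflexive sheaves on $\PP^j$ with fixed rank and degree, with $\mu_{\max}$ bounded above and with $a_{j-2}$ bounded below, are bounded over $\ZZ$ \cite[Section 4]{La1}, \cite{La2}.
\end{enumerate}

A \emph{weight} on a quiver is a real linear function $w$ of the dimension vector, and $w>0$ means that all its coefficients are positive. A \emph{$w$-maximiser} of a representation $V$ is a subrepresentation on which $w$ is largest. Thus $V$ is $w$-semistable in the sense of King \cite{Kin}, up to his sign convention, when $0$ and $V$ are both maximisers.

\subsection{Stability Conditions}\label{sec-stab}

Choose real numbers $\phi_j$ with $0<\phi_j-\phi_{j+1}<1$, complex numbers $\rho_j\in\RR_{>0}\exp(i\pi\phi_j)$, and a class $U\in\Lambda\otimes\mathbb{C}$ of rank one. The associated polynomial stability condition has heart $\cA^q$, where $q(j)=\lceil\phi_j\rceil-1$, and central charge
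\[ Z(E)(x)=\sum_j\rho_j\,(H^jU)(E)\,x^j. \]
A nonzero $E\in\cA^q$ is semistable if no nonzero subobject has larger phase than $E$ for $x\gg0$. On a smooth variety, Riemann--Roch shows that these are exactly the stability conditions of \cite[Theorem 3.2.2]{Bay} with ample class $H$. For PT-stability on a three-fold, $U$ is real and $\phi_2+1>\phi_0>\phi_3+1>\phi_1$. Fixing the whole Chern character selects an open and closed substack of $\MM$.

It is convenient to linearise the condition and to change the heart.

\begin{definition}
An \emph{admissible pair} $(p,\theta)$ consists of a perversity $p$ and a Laurent polynomial $\theta=\sum\theta_jx^j$ over $\Lambda$, together with expressions $\theta_j=H^jU_j$ for all $j\geq0$. For each $j\geq0$ we require that either
\begin{itemize}
\item $(-1)^{p(j+1)}\rk U_j>0$, or
\item $\rk U_j=0$, $\rk U_{j+1}\neq0$ and $p(j+2)=p(j)-1$. In this case $j$ is called \emph{critical}.
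\end{itemize}
\end{definition}

We order the values of $\theta$ by their behaviour for $x\gg0$. A \emph{maximiser} of $E\in\cA^p$ is a subobject on which $\theta$ is largest, and $E$ is \emph{$\theta$-semistable} if $0$ and $E$ are both maximisers. By \eqref{lead}, on $j$-dimensional objects of $\cA^p$ the function $\theta_j$ vanishes if $j$ is critical, and has the sign $\ep_j$ otherwise.

Define perversities $p^-\leq p\leq p^+$ as follows. If $j$ is critical, $p^\pm(j)=p(j)$. If not, $p^-(j)=p(j+1)$ and $p^+(j)=p(j+1)+1$. Put $\cS=D^{\leq p^-}\cap D^{\geq p^+}$.

\begin{lemma}\label{hearts}
Let $q$ be a perversity with $p^-\leq q\leq p^+$. The $\theta$-semistable objects of $\cA^q$ lie in $\cS$. They, and the short exact sequences between them, do not depend on $q$.
\end{lemma}

\begin{proof}
On objects of $\cA^q$ of non-critical dimension $j$, the function $\theta$ is positive if $q(j)=p^-(j)$ and negative if $q(j)=p^+(j)$. So semistable objects lie in $\cS$ by (P1).

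Let $E\in\cS$ and $F\subset E$. By (P2) there is $F_1\subset F$ with $F_1\in D^{\leq p^-}$ and $F/F_1\in D^{\geq p^-+1}$. Likewise there is $F_2\supset F_1$ with $F_2/F_1\in D^{\leq p^+-1}$ and $E/F_2\in D^{\geq p^+}$. Then $\theta(F)\leq\theta(F_1)\leq\theta(F_2)$, and both $F_2$ and $E/F_2$ lie in $\cS$. Hence semistability can be tested on exact triangles with all terms in $\cS$, and these do not involve $q$.
\end{proof}

Return to a polynomial stability condition. Let $v$ be the class of a $d$-dimensional object of its heart $\cA^q$, and put
\[ \phi=\phi_d-q(d),\qquad \theta(F)=x^{-d}\operatorname{Im}\big(Z(F)\overline{Z(v)}\big). \]
For objects of class $v$, semistability is $\theta$-semistability in $\cA^q$. We have $\theta_j=H^jU_j$, where $\rk U_j$ is a positive multiple of $\sin\pi(\phi_j-\phi)$. Setting $p(j+1)=\lfloor\phi_j-\phi\rfloor$ and $p(0)=p(1)$ gives an admissible pair, with
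\[ p^-(j)=\lfloor\phi_j-\phi\rfloor\leq q(j)\leq\lceil\phi_j-\phi\rceil=p^+(j). \]
By Lemma \ref{hearts}, it suffices to prove Theorem \ref{main} for $\theta$-semistability in $\cA^p$, where $(p,\theta)$ is any admissible pair.

Admissible pairs can be shifted, so we may assume $p(0)=0$. They can also be dualised. The perversity $\bar p$ and the classes $(-1)^{j+1}U_j^\vee$ give an admissible pair with $\bar\theta(\DD E)=-\theta(E)$. Duality changes the sign of every $\ep_j$, and $F\mapsto\DD(E/F)$ is a bijection on maximisers.

\section{Maximisers and Their Restrictions}

From here until Section \ref{sec-final}, we assume that $\theta_j=0$ for $j<0$.

\subsection{Existence and Boundedness}

Let $\Max_j(E)$ be the set of subobjects that maximise $\theta_{\geq j}=\sum_{i\geq j}\theta_ix^i$. By additivity, it is closed under sums and intersections. Write $F\equiv_jF'$ if $(F+F')/(F\cap F')$ has dimension less than $j$.

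Let $F^{+j}$ and $F^{-j}$ denote the largest and the smallest subobject of $E$ in the $\equiv_{j+1}$-class of $F$, when they exist. By (P2), the first exists if $\ep_j=1$ and the second if $\ep_j=-1$; we denote this one by $F^{(j)}$. If $j$ is not critical, the maximum of $\theta_j$ on the $\equiv_{j+1}$-class of $F$ is attained exactly on the $\equiv_j$-class of $F^{(j)}$.

\begin{lemma}\label{max}
Let $E$ range over a bounded collection in $\cA^p$. Every $\Max_j(E)$ is nonempty.
\begin{itemize}
\item[(a)] If $j$ is critical, then both $F^{\pm j}$ exist for $F\in\Max_{j+1}(E)$, and are given by perverse truncations. The set $\Max_j(E)$ is a union of $\equiv_{j+1}$-classes.
\item[(b)] If $j$ is not critical, or if $j=0$, then the $\equiv_j$-classes in $\Max_j(E)$ have representatives in a bounded collection.
\end{itemize}
\end{lemma}

\begin{proof}
We use descending induction on $j$, noting that $\theta_j$ takes finitely many values on a bounded collection. If neither $j$ nor $j+1$ is critical, use the objects $F^{(j)}$.

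Let $j$ be critical. By duality, assume $\ep_j=1$, so that $\ep_{j+1}=-1$. For $F\in\Max_{j+1}(E)$ we have $F^{-(j+1)}\equiv_{j+1}F$, so $F^{-j}=F^{-(j+1)}$. Since $\theta_j$ is constant on $\equiv_{j+1}$-classes, we obtain (a) and nonemptiness. If $j=0$, then $F^{+0}/F^{-0}$ has bounded length, which gives (b).

Finally, let $j+1$ be critical. We must maximise $\theta_j$ over the subobjects of $T=F^{+(j+1)}/F^{-(j+1)}$, for a bounded collection of $F$. By duality and a shift, assume $p(j)=p(j+1)=0$. Modulo $\equiv_j$, subobjects of $T$ then correspond to subsheaves of $\cH^0(T)$. Only those whose quotient is zero or pure of dimension $j+1$ matter. Among these, the ones with $\theta_j\geq0$ are bounded, by \eqref{lead} and (G).
\end{proof}

\subsection{Restriction to a Divisor}

Call the zero scheme $D$ of a section of $\OO(m)$ \emph{$c$-large} if $m\geq c$ and $D$ contains no curve of degree at most $c$. Then $D$ contains no positive-dimensional subvariety of degree at most $c$. We first treat sheaves.

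\begin{lemma}\label{bog}
Let $K$ be a pure sheaf of dimension $j$ with $a_j(K)=r$, and let $\rho$ be a finite linear projection of its support to $\PP^j$. Then $\mu_{\max}(\rho_*K)\leq\mu_{\max}(K)+r$. If $j\geq2$, and the Harder--Narasimhan factors of $K$ have multiplicities $r_i$ and slopes $\mu_i$, then
\[ a_{j-2}(K)\leq\tfrac12\textstyle\sum r_i\mu_i^2+\mathrm{const}(r,j). \]
\end{lemma}

\begin{proof}
We may assume that $K$ is semistable. Suppose that two consecutive Harder--Narasimhan slopes of $\rho_*K$ differ by more than $1$. The corresponding step $K'$ of the filtration is mapped into $K'(1)$ by every linear form. It is therefore a subsheaf of $K$, and destabilises $K$. So all the slopes of $\rho_*K$ lie within $r$ of $\mu(K)$. Now apply (L1) to its factors.
\end{proof}

\begin{lemma}\label{robust}
Let $T$ range over a bounded collection of pure sheaves of dimension $j\geq2$, and fix $C$. There are a number $c$ and a bounded collection of saturated subsheaves $T'\subset T$ with the following property. If $D$ is $c$-large and $G\subset T_D$ satisfies
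\[ a_{j-2}(G)/m+a_{j-1}(G)/2\geq-C, \]
then $G\equiv_{j-1}T'_D$ for one of the $T'$.
\end{lemma}

\begin{proof}
Let $K\subset T$ be the preimage of $G$. It is an extension of $G$ by $T(-m)$, so
\[ a_{j-2}(K)+\tfrac m2a_{j-1}(K)=a_{j-2}(T)-\tfrac m2a_{j-1}(T)+a_{j-2}(G)+\tfrac m2a_{j-1}(G)\geq-O(m). \]
Lemma \ref{bog} gives $\sum r_i\mu_i(\mu_i+m)\geq-O(m)$. Since $T(-m)\subset K\subset T$, we have $-m-O(1)\leq\mu_i\leq O(1)$, so each summand is at most $O(m)$. Hence every $\mu_i$ is within $O(1)$ of either $0$ or $-m$.

Let $K'\subset K$ be the step of the filtration formed by the slopes near $0$. Let $r'$ be its multiplicity and $T'$ its saturation in $T$. By (G), $T'$ lies in a bounded collection independent of $D$, and $a_{j-1}(T'/K')=O(1)$. The sheaf $T'/K'$ embeds in $T/K$, so it is supported on $D$. For large $c$ it therefore has dimension less than $j-1$. Thus $T'_D\subset G$ at all points of dimension $j-1$. Finally,
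\[ a_{j-1}(G)=a_{j-1}(K)-a_{j-1}(T(-m))=mr'+O(1)=a_{j-1}(T'_D)+O(1). \]
The difference of the two cycles is effective, of bounded degree and supported on $D$. So it is zero.
\end{proof}

For the rest of this section, assume that $p(0)=p(1)=0$. The perversity $p'$ and the classes
\[ U'_j=U_{j+1}\cdot H/(1-\exp(-mH)) \]
form an admissible pair $(p',\theta')$, and $\theta'_j(E_D)=\theta_{j+1}(E)$.

\begin{lemma}\label{trans}
Let $N$ range over a bounded collection of objects of $\cA^p$ with no nonzero $0$-dimensional subobject. If $c$ is large and $D$ is $c$-large, then $N_D\in\cA^{p'}$, and the following hold.
\begin{itemize}
\item[(a)] If $j\geq2$ and $N$ has no subobject (resp.\ quotient) of dimension $j$, then $N_D$ has none of dimension $j-1$.
\item[(b)] If $N$ has no subobject (resp.\ quotient) of dimension $1$, then the $0$-dimensional subobjects (resp.\ quotients) of $N_D$ have length bounded independently of $D$. They vanish if $D$ avoids a finite set depending on $N$.
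\end{itemize}
\end{lemma}

\begin{proof}
By (P3), the conditions defining $\cA^{p'}$ hold at non-closed points. They hold at a closed point $\xi$ because $N$ lies in degrees at most $0$ and $H^i_\xi(N)=0$ for $i\leq0$.

If $N$ has no quotient of dimension $j$, then $\dim\cH^i(N)<j$ for $i\geq p(j)$. The sheaf $\cH^{p(j)}(N_D)$ is supported on $D$, and is an extension of a subsheaf of $\cH^{p(j)+1}(N)(-m)$ by a quotient of $\cH^{p(j)}(N)$. With (P1), this proves the claims on quotients. The same argument applied to $\DD N$ proves those on subobjects.
\end{proof}

We single out a set $\sM(E)\subset\Max_1(E)$, and a subobject $F^\circ\subset F$ for each $F\in\sM(E)$.
\begin{itemize}
\item If $1$ is not critical, $\sM(E)=\{F^{+0}:F\in\Max_1(E)\}$ and $F^\circ=F$.
\item If $1$ is critical, $\sM(E)=\{F^{+1}:F\in\Max_1(E)\}$ and $F^\circ=(F^{-1})^{+0}$. Then $F/F^\circ$ is zero or a pure $1$-dimensional sheaf.
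\end{itemize}
For $E$ in a bounded collection, these objects are bounded by Lemma \ref{max}. They have finitely many Hilbert polynomials, so chains in $\sM(E)$ have bounded length.

Below, $D$ avoids the support of the largest $0$-dimensional subobject $0^{+0}$ of $E$. For $F\subset E$, we write $F_D$ for the subobject $(F^{+0})_D$ of $E_D$.

\begin{pro}[Restriction of maximisers]\label{restrict}
Let $E$ range over a bounded collection in $\cA^p$. There is a number $c$ such that the following hold whenever $D$ is $c$-large and avoids a finite set depending on $E$.
\begin{itemize}
\item[(a)] For each $F\in\sM(E)$, the subobject $F_D$ is a maximiser of $E_D$. Every maximiser $G$ of $E_D$ satisfies $G\equiv_1F_D$ for some $F\in\sM(E)$.
\item[(b)] If $F,F'\in\sM(E)$, and $F_D\subset F'_D$ away from finitely many points, then $F\subset F'$.
\item[(c)] If $D$ also avoids a finite set depending on $F\in\sM(E)$, then every maximiser $G\equiv_1F_D$ satisfies $F^\circ_D\subset G\subset F_D$.
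\end{itemize}
\end{pro}

\begin{proof}
We may assume $0^{+0}=0$. All the subobjects of $E$ that occur will lie in bounded collections independent of $D$, and we choose $c$ to suit all of them. Let $G$ be a maximiser of $E_D$.

\emph{Step 1. For each $j\geq2$ there is $F\in\Max_j(E)$, in such a bounded collection, with $G\equiv_{j-1}F_D$.} It suffices to arrange the congruence, because then $\theta_{\geq j}(F)$ is largest by the maximality of $G$. By descending induction, we have $F\in\Max_{j+1}(E)$ with $G\equiv_jF_D$.

If $j$ is not critical, replace $F$ by $F^{(j)}$. By Lemma \ref{trans}, away from finitely many points we have $G\subset F_D$ if $\ep_j=1$, and $G\supset F_D$ if $\ep_j=-1$. Maximality forces $G\equiv_{j-1}F_D$.

If $j$ is critical, put $T=F^{+j}/(F^{-j})^{+0}$. By Lemma \ref{trans}, $G$ lies between $F^{-j}_D$ and $F^{+j}_D$, up to $0$-dimensional objects of bounded length. Comparing $G$ with $F^{-j}_D$, we find that the induced subobject $G'\subset T_D$ satisfies $\theta'_{j-2}(G')\geq-O(1)$. This bound persists for the dual pair if we replace $(T,G')$ by $(\DD T,\DD(T_D/G')(-m)[1])$. So we may assume $p(j-1)=p(j)=h$.

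Let $\bar T$ be the quotient of $\cH^h(T)$ by its subsheaves of dimension less than $j$. Consider the maps
\[ \cH^h(T_D)\hookleftarrow\cH^h(T)|_D\twoheadrightarrow\bar T_D. \]
The cokernel of the first and the kernel of the second have dimension at most $j-2$, and have $a_{j-2}=O(m)$. They change $\theta'_{j-2}$ by $O(1)$. By \eqref{lead}, the subsheaf of $\bar T_D$ induced by $\cH^h(G')$ satisfies the hypothesis of Lemma \ref{robust}. The resulting subsheaf of $\bar T$ determines a subobject of $T$, and hence the required subobject of $E$.

\emph{Step 2.} We now have $G\equiv_1F_D$ with $F\in\Max_2(E)$. If $1$ is critical, then $\theta'_0(G)=\theta_1(F)$, so $F\in\Max_1(E)$. If not, replace $F$ by $F^{(1)}$. Lemma \ref{trans}(b) gives $\theta'_0(G)\leq\theta_1(F)+O(1/m)$. Only finitely many values of $\theta_1$ occur, so again $F\in\Max_1(E)$ for large $m$. Passing to the corresponding member of $\sM(E)$ proves the second assertion of (a).

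In (b), the object $(F+F')/F'$ has dimension at most $1$, because $D$ is ample, and $\theta_1$ vanishes on it. It is zero by the definition of $\sM(E)$.

\emph{Step 3.} If $1$ is critical, then $\theta'(G)=\theta'(F_D)$, which completes (a). Part (c) then follows from Lemma \ref{trans}(b).

Suppose $1$ is not critical. If $D$ avoids a finite set depending on $F\in\sM(E)$, the same lemma shows that every subobject $G'\equiv_1F_D$ satisfies
\begin{equation}\label{cmp}
\theta'(G')\leq\theta'(F_D),\quad\text{with equality only if }G'=F_D.
\end{equation}
Fix a maximal chain $F_1\subset\dots\subset F_l$ in $\sM(E)$, and let $D$ avoid the finite sets attached to its members. Put $F_0=0$ and $F_{l+1}=E$. For $1\leq i\leq l+1$, let $G_i=(G+(F_{i-1})_D)\cap(F_i)_D$. By Step 2 and the maximality of the chain, $G_i$ is $\equiv_1$ to the restriction of a member of the chain. So \eqref{cmp} gives
\[ \theta'(G)=\sum_{i=1}^{l+1}\theta'(G_i)-l\,\theta'((F_1)_D)\leq\theta'((F_1)_D). \]
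This completes (a), and (c) follows from \eqref{cmp}.
\end{proof}

\section{From Complexes to Quiver Representations}

In this section, $p(0)=0$. Existence statements are understood to hold after a surjective affine \'etale base change of $S$. The only base change occurs in Lemma \ref{covers}, and it is unnecessary over an infinite field.

\subsection{Covers}

Let $\sigma_0,\dots,\sigma_e$ be sections of $\OO(m)$ with no common zero, and put
\[ X'=\Big\{\sum\sigma_it_0^it_1^{e-i}=0\Big\}\subset X\times\PP^1. \]
The projection $\pi_1:X'\to X$ is finite, flat and Gorenstein of degree $e$, and $\pi_{1*}\OO_{X'}$ is an extension of $\OO(-m)^{e-1}$ by $\OO$. The fibre of $X'$ over $t\in\PP^1$ is the zero scheme $D_t$ of a section of $\OO(m)$. Each point of $X$ lies on finitely many $D_t$.

We call $\pi_1$ an \emph{elementary cover}. A \emph{cover} $\pi:Y\to X$ is a composite of elementary covers. We pull back $\OO(1)$ to $Y$, and identify $\Lambda$ with its pullback; this is possible because $[\pi_*\OO_Y]$ is a unit. The functors $\pi^*$ and $\pi_*$ are t-exact for every perversity, and annihilate no nonzero object.

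Write $[\pi_*\OO_Y]=\delta(1-\kappa H+\cdots)$. For a sheaf $G$ on $Y$ of dimension at most $1$, put
\[ \chi_\pi(G)=(\chi(G)+\kappa a_1(G))/\delta, \]
so that $\chi_\pi(\pi^*T)=\chi(T)$. Let $\cT$ be a bounded collection of pure $1$-dimensional sheaves. We call $\pi$ \emph{rigid for $(\cT,C)$} if, for every $T\in\cT$,
\begin{itemize}
\item each irreducible component of the support of $T$ has irreducible preimage, and
\item each saturated subsheaf $G\subset\pi^*T$ with $\chi_\pi(G)\geq-C$ is the pullback of a subsheaf of $T$.
\end{itemize}

\begin{lemma}\label{covers}
Given $c$, $\cT$ and $C$, there is an elementary cover $\pi_1$ that is rigid for $(\cT,C)$ and has all $D_t$ $c$-large. There is then a constant $C'$ such that $\pi_1\pi'$ is rigid for $(\cT,C)$ whenever $\pi'$ is a cover of $X'$ that is rigid for $(\pi_1^*\cT,C')$.
\end{lemma}

\begin{proof}
Embed $X$ in $\PP^N_S$, and fix $e\geq\max(N,2)$. Enlarge $c$ to exceed the degrees of the supports in $\cT$. Consider the affine space over $\ZZ$ of tuples $(\sigma_i)$ of forms of degree $m$ on $\PP^N$. Those with no common zero form an open set that meets every fibre.

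Let $\Gamma\subset\PP^N_k$ be an integral curve of degree at most $c$, and put $d=m\deg\Gamma$. The tuples restrict to a linear space of dimension at least $(e+1)d-O(1)$ on the normalisation $\tilde\Gamma$. Suppose the binary form is reducible over $k(\Gamma)$. Then it is a product of sections of line bundles on $\tilde\Gamma\times\PP^1$, of bidegrees $(d_1,e_1)$ and $(d_2,e_2)$ with $e_1,e_2<e$. Such products depend on at most
\[ (d_1+1)(e_1+1)+(d_2+1)(e_2+1)+g(\tilde\Gamma)\leq ed+O(1) \]
parameters. The curves $\Gamma$ are bounded. So for large $m$, the tuples that are reducible over some $\Gamma$ form a constructible set of codimension at least $2$ in every fibre, and its closure contains no fibre over $\Spec\ZZ$. The remaining open set has a point over a surjective \'etale $\ZZ$-scheme, and over every infinite field. For such a point, every $\Gamma$ has irreducible preimage and lies in no $D_t$.

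Let $G\subset\pi_1^*T$ be saturated, and put $T'=T\cap\pi_{1*}G$. Then $T'$ is saturated and $\pi_1^*T'\subset G$. Also $\pi_{1*}G/T'\subset T(-m)^{e-1}$, so $\chi(G)\leq O(1)-m(a_1(G)-a_1(T'))$. Since $\kappa=m(e-1)/e$, this reads
\[ e\,\chi_{\pi_1}(G)\leq O(1)-\tfrac me\,a_1(G/\pi_1^*T'). \]
For large $m$, the bound $\chi_{\pi_1}(G)\geq-C$ therefore forces $G=\pi_1^*T'$.

The number $\kappa$ is additive in towers. Hence, on subsheaves of $\pi'^*\pi_1^*T$, the difference $e\chi_{\pi_1\pi'}-\chi_{\pi'}$ is bounded independently of $\pi'$. Moreover $\chi_{\pi_1\pi'}\circ\pi'^*=\chi_{\pi_1}$. The last assertion follows by descending in two stages.
\end{proof}

\subsection{Quiver Sheaves on the Projective Line}

Let $\cV$ be a representation of a quiver $Q'$ in coherent sheaves on $\PP^1$. By a subsheaf of $\cV$ we mean a subrepresentation, and we regard $\rk\cV$ and $\chi\cV$ as dimension vectors. Put
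\[ K_a\cV=\big(H^0(\cV(a))\rightrightarrows H^0(\cV(a+1))\big). \]
This is a representation of the quiver $Q$ formed by two copies of $Q'$, with two new arrows for each vertex. For any representation $V=(V^0,V^1)$ of $Q$, put $\rk V=\dim V^1-\dim V^0$ and $\chi V=\dim V^0-a\rk V$.

Fix weights $w',u,\psi$ on $Q'$, and put
\[ g=u\circ\chi+\psi\circ\rk,\qquad w=a\,w'\circ\rk+g. \]
Call a subsheaf $\cF\subset\cV$ \emph{good} if its fibre $\cF_t$ is a $w'$-maximiser of $\cV_t$ for all but finitely many $t$. Sums and intersections of good subsheaves are good. Call $\cF$ \emph{optimal} if it maximises $g$ among good subsheaves.

\begin{lemma}\label{kronecker}
Suppose that $u-w'>0$. Let $\cV$ range over a bounded collection in which optimal subsheaves exist and are bounded. For $a\gg0$, the $w$-maximisers of $K_a\cV$ are exactly the $K_a\cF$ with $\cF$ optimal. Moreover, every subrepresentation $V$ of $K_a\cV$ has $\rk V\geq0$, and $\rk V=0$ if and only if $V$ comes from a torsion subsheaf of $\cV$.
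\end{lemma}

\begin{proof}
For $V\subset K_a\cV$, let $\cG$ be the cokernel of the canonical map $V^0\otimes\OO(-a-2)\to V^1\otimes\OO(-a-1)$. This map is injective, being a restriction of the Beilinson resolution of $\cV$. Thus $V=K_a\cG$, and $V$ and $\cG$ have the same $\rk$ and $\chi$. Let $\cF$ and $\cN$ be the image and the kernel of $\cG\to\cV$. Since $H^0(\cN(a+1))=0$, the sheaves in $\cN$ are locally free and $\chi\cN\leq-(a+1)\rk\cN$. The last assertion follows.

Let $b$ be the maximum of $w'$ on a general fibre $\cV_t$. Optimal subsheaves give $w\geq ab-O(1)$. Filter $H^0(\cV(a))$ by the order of vanishing at $t$. Apart from a piece of bounded dimension, all the factors are $\cV_t$, so $w'(V^0)\leq ab+O(1)$. Now
\[ w(V)=w'(V^0)+(u-w')(\chi\cG)+\psi(\rk\cG). \]
If $V$ is a maximiser, the last two terms together are at least $-O(1)$. The vector $\chi\cF$ is bounded above, and $\rk\cF$ is bounded. So for large $a$ we get $\cN=0$, and $\chi\cF$ is bounded. Then $w(V)=a\,w'(\rk\cF)+g(\cF)$ with $g(\cF)=O(1)$. Hence $\cF$ is good, and therefore optimal. Conversely, all optimal subsheaves give the same value of $w$.
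\end{proof}

\subsection{The Induction}

A \emph{test system} consists of a cover $\pi:Y\to X$, an acyclic quiver $Q$, and a representation $P=(P_\nu)$ of $Q$ in vector bundles of constant positive ranks on $Y$, with $[\pi_*P_\nu]\in\Lambda$. Put
\[ \Psi(G)=R\Gamma(Y,P\otimes G),\qquad\Phi=\Psi\circ\pi^*,\qquad[w]=\sum w_\nu[\pi_*P_\nu]. \]
A weight whose class has rank zero vanishes on $\Psi(N)$ for every $0$-dimensional sheaf $N$.

A \emph{lifted maximiser} of $E$ is a subobject $G\subset\pi^*E$ such that $\pi^*F_1\subset G\subset\pi^*F_2$ for some maximisers $F_1\equiv_1F_2$. If $0$ is not critical, it is simply the pullback of a maximiser.

\begin{pro}\label{induction}
Let $\cB$ be a bounded collection in $\cA^p$, and $\cW$ a finite set of vector bundles of positive rank with classes in $\Lambda$. Let $(\cT,C)$ be as above. There are a test system, rigid for $(\cT,C)$, and weights $w,z$, with the following properties for all $E\in\cB$.
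\begin{enumerate}
\item There is $\gamma\in\RR[H]$ of positive rank such that every $\gamma[W]$, $W\in\cW$, is one of the classes $[\pi_*P_\nu]$.
\item The complexes $\Phi(E)$, and $\Psi(G)$ for lifted maximisers $G$, are concentrated in degree $0$. The maps $\Psi(G)\to\Phi(E)$ are injective, and their images are exactly the $w$-maximisers.
\item We have $[z]\in H\Lambda$. For every $0$-dimensional sheaf $N$ on $Y$, the $z$-maximisers of $\Psi(N)$ are the $\Psi(N')$ with $N'\subset N$.
\item If $0$ is not critical, there is a weight $\bar w$ with $[\bar w]\in H\Lambda$ and $\ep_0(w-\bar w)>0$, whose maximisers in $\Phi(E)$ are as follows. If $\ep_0=1$, they are given by injections $\Psi(N)\to\Phi(E)$, where $N$ runs over the $0$-dimensional subobjects of $\pi^*E$. If $\ep_0=-1$, they are the kernels of surjections $\Phi(E)\to\Psi(N)$, where $N$ runs over the $0$-dimensional quotients. In both cases $N=0$ is allowed.
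\end{enumerate}
\end{pro}

We may enlarge $\cW$ so that it spans $\Lambda$. Then the dimension vector of $\Phi(F)$ determines the Hilbert polynomial of $F$. Applying $\Phi$ to the sequence $0\to F\cap F'\to F\oplus F'\to F+F'\to0$, we see that (2) implies
\begin{equation}\label{order}
\Phi(F)\subset\Phi(F')\iff F\subset F'\qquad\text{for maximisers }F,F'.
\end{equation}

\begin{proof}
The statement is self-dual: replace $P$ by $P^\vee\otimes\omega_\pi$, reverse the arrows, and change the signs of the weights. So we assume $\ep_0=1$. We use induction on the largest dimension $n$ of a member of $\cB$.

Let $n=0$. Take $Y=X$, with vertices $\OO(-l)$, $\OO(l)$ and the $W\in\cW$, where $l\gg0$. As arrows, take generators of the modules of maps $\OO(-l)\to W$, $W\to\OO(l)$ and $\OO(-l)\to\OO(l)$. Let $z$ be the dimension at $\OO(-l)$ minus the dimension at $\OO(l)$. A section of $\OO(2l)$ that is invertible on $N$ shows that $z\leq0$ on subrepresentations of $\Psi(N)$. If equality holds, the subspace at $\OO(-l)$ is preserved by the ratios of sections, so it comes from a subsheaf $N'$. The arrows into and out of $W$ then force the subspace at $W$ to be $H^0(W\otimes N')$. Take $w=z$ if $0$ is critical. Otherwise take $\bar w=z$ and $w=z+(1,\dots,1)$.

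Now let $n\geq1$.

\medskip\noindent\emph{Step 1: the choices.}
Consider the following subobjects of $E\in\cB$: the objects $0$, $0^{+0}$ and $E$; the maximisers; and, for $F\in\sM(E)$, the objects $F$, $F^\circ$ and, if $0$ is critical, $F^{-0}$. Let $\cB_1$ be the bounded collection of subquotients formed from them. Choose $C_0$ with $|\theta_0|\leq C_0$ on $\cB_1$, and let $l$ bound the size of chains in $\sM(E)$. Let $f(E)$ be the value of $\theta_0$ on the maximisers of $E$.

Add the sheaves $F/F^\circ$ to $\cT$. Enlarge $C$ by an amount that depends only on $\cB$ and $\theta$, as required in Step 2. Choose $\pi_1:X'\to X$ by Lemma \ref{covers}, with $c$ large enough for Proposition \ref{restrict}, and for Lemma \ref{trans} applied to the members of $\cB_1$ modulo their $0$-dimensional subobjects.

For $N\in\cB_1$, let $N_t$ be the derived restriction of $\pi_1^*N$ to the fibre over $t\in\PP^1$, regarded as an object on $X'$. Then $\pi_{1*}N_t=N_{D_t}$. Since $\pi_{1*}$ is exact and faithful and preserves $\theta'$, Proposition \ref{restrict} holds for $E_t$, for all but finitely many $t$.

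Let $\cI$ be the bounded collection of images in $(E/F)_t$ of maximisers of $E_t$, for $F\in\sM(E)$. Let $C_1$ bound $\rk U_0\cdot\length$ on its $0$-dimensional members, and put
\[ C_2=(4l+4)C_0+C_1. \]

If $0$ is not critical, we make two more preparations.

First, each $I\in\cI$ of dimension $d>0$ has a $0$-dimensional subquotient with $\rk U_0\cdot\length>eC_2$, and these can be chosen in a bounded way. Indeed, for a general section of $\OO(b)$, the kernel of $I\to I(b)$ or the cokernel of $I(-b)\to I$ has dimension $d-1$ and $|a_{d-1}|\geq b/2$. Now iterate.

Second, we enlarge $\cW$ so that, modulo $H\Lambda$, the class $U_0$ lies in the interior of the cone spanned by $\cW$. To see that this is possible, consider the cone in $\Lambda/H\Lambda$ spanned by all vector bundles with class in $\Lambda$. It spans $\Lambda/H\Lambda$ and is closed under products. It contains $b-[W]$ for large $b$, as the kernel of a surjection $\OO(-i)^b\to W$ shows. So $1$ is an interior point. Any class of positive rank is a power of a class near $1$, and hence lies in the cone.

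Let $\cB'$ be a bounded collection in $\cA^{p'}$ on $X'$, of dimension less than $n$, that contains:
\begin{itemize}
\item the perverse cohomology objects of all the $N_t$, for $N\in\cB_1$;
\item the sheaves $\pi_1^*N$, for $0$-dimensional $N\in\cB_1$;
\item the terms of the short exact sequences defining the members of $\cI$ and their chosen subquotients.
\end{itemize}
Apply the induction hypothesis to $(p',\theta')$, $\cB'$, $\cW$ and $(\pi_1^*\cT,C')$. We obtain $\pi':Y\to X'$, together with $P',\Psi',\Phi',w',z'$, and $\bar w'$ if $1$ is not critical. Put $\pi=\pi_1\pi'$.

After rescaling $w'$, there is a weight $u$ with
\begin{equation}\label{u}
u-w'>0,\qquad e[u]\equiv U_0\bmod H\Lambda,\qquad u(\Phi'I)>C_2\ \text{ if }I\in\cI,\ \dim I>0.
\end{equation}
If $0$ is not critical, property (1) lets us choose $u>0$ with the required class, and we scale $w'$ down. The last inequality follows from the chosen subquotients.

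If $0$ is critical, then $1$ is not, and $\ep_1=-1$. Choose $u_0$ with $e[u_0]=U_0$. For $\lambda\gg0$, put $u=\lambda\bar w'+u_0$ and replace $w'$ by $\lambda w'$. Property (4) gives $\bar w'(\Phi'I)>0$ when $\dim I>0$, so \eqref{u} holds. Since $\rk U_0=0$, the weights $u$ and $\bar w'$ have the same maximisers on $\Phi'(\cB')$.

Finally, since the vertex classes span $\Lambda$, there is a weight $\psi$ with
\[ [u]\cdot[\pi_{1*}\OO_{X'}]+[\psi]\cdot(1-[\OO(-m)])=U_0. \]

Let $\tau:Y\to\PP^1$ be induced by $X'\to\PP^1$. Put $\cV(G)=R\tau_*(P'\otimes G)$, and abbreviate $\cV(\pi^*N)$ to $\cV(N)$. Then $g(\cV(N))=\theta_0(N)$, and the derived fibre of $\cV(N)$ at $t$ is $\Phi'(N_t)$. For $N\in\cB_1$ with largest $0$-dimensional subobject $N_0$, we also include the objects $(N/N_0)_t$ in $\cB'$. Then $\cV(N/N_0)$ is locally free by Lemma \ref{trans}, so $\cV(N)$ is a sheaf with torsion $\cV(N_0)$.

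If $G$ is a lifted maximiser of $E$, then $\cV(G)$ is a good subsheaf of $\cV(E)$, and $g(\cV(G))=f(E)$. \emph{We claim that these are exactly the optimal subsheaves.}

Let $\cF\subset\cV(E)$ be good. For all but finitely many $t$, we have
\[ \Phi'(G_t)\subset\cF_t\subset\Phi'(G'_t) \]
for maximisers $G_t\equiv_1G'_t$ of $E_t$, which coincide unless $1$ is critical. By Proposition \ref{restrict} and \eqref{order}, there is a unique $F(t)\in\sM(E)$ with $G_t\equiv_1F(t)_t$. Call $\cF$ \emph{constant} if $F(t)$ takes one value $F$ infinitely often.

\medskip\noindent\emph{Step 2: if $\cF$ is constant, then $g(\cF)\leq f(E)$, with equality only if $\cF$ comes from a lifted maximiser.}
By Proposition \ref{restrict}(c), $\cF$ lies between $\cV(F^\circ)$ and $\cV(F)$ at the generic point of $\PP^1$. Since $\cV(E/F)$ is torsion-free, $\cF\subset\cV(F)$. There are three cases.

Suppose that neither $0$ nor $1$ is critical. Then $\cV(F)/\cF$ is torsion and $u>0$. So $g(\cF)\leq\theta_0(F)\leq f(E)$, and equality forces $\cF=\cV(F)$ with $F$ a maximiser.

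Suppose that $0$ is critical. Then $\cQ=\cV(F)/\cF$ is torsion, and $g(\cF)=\theta_0(F)-u(\chi\cQ)$. Let $\cQ'$ be the image of $\cV(F^{-0})$ in $\cQ$. It is filtered by quotients of the ordinary fibres of $\cV(F^{-0})$. Such a fibre is $\Phi'$ of the zeroth perverse cohomology of $(F^{-0})_t$, and this object has no $0$-dimensional quotient because $\cH^0(F^{-0})=0$. By (4), $u(\chi\cQ')>0$ unless $\cQ'=0$. Next, $H^0(\cQ/\cQ')$ is a quotient of $\Psi'(\pi^*(F/F^{-0}))$. By (4) again, $u$ is non-negative on it, and vanishes only if it comes from a quotient sheaf of $\pi^*(F/F^{-0})$. This proves the assertion in this case.

Suppose that $1$ is critical. Since $u>0$, we may assume that $\cF$ is saturated. Then $\cF\supset\cV(F^\circ)$. Put $T=F/F^\circ$ and $\bar\cF=\cF/\cV(F^\circ)$. Let $G\subset\pi^*T$ be the saturation of the image of $\bigoplus_\nu\tau^*\bar\cF_\nu\otimes(P'_\nu)^\vee$. Infinitely many fibres of $\bar\cF$ come from subsheaves of the fibres of $\pi^*T$, so $\bar\cF=\cV(G)$.

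The difference $g(\cV(G))-\rk U_0\cdot\chi_\pi(G)$ is a linear function of the cycle of $G$. On pullbacks it equals $\theta_0-\rk U_0\cdot\chi$. By irreducibility of the preimages, the cycle of $G$ is the pullback of a rational cycle between $0$ and the cycle of $T$. So the difference is bounded in terms of $\cB$ and $\theta$ alone. We can therefore take $C$ in Step 1 so large that $\chi_\pi(G)<-C$ implies $g(\cF)<-C_0\leq f(E)$. In the remaining case, rigidity gives $\cF=\cV(F')$ with $F^\circ\subset F'\subset F$. Then $F'\in\Max_1(E)$ and $g(\cF)=\theta_0(F')$, as required.

\medskip\noindent\emph{Step 3: every good $\cF$ satisfies $g(\cF)\leq(2l+1)C_0$.}
Take a maximal chain $F_1\subset\dots\subset F_b$ in $\sM(E)$, and put $F_0=0$ and $F_{b+1}=E$. The sheaves $\cF^i=(\cF+\cV(F_{i-1}))\cap\cV(F_i)$ are good. By \eqref{order} and Proposition \ref{restrict}(b), the objects $F(t)$ attached to $\cF^i$ lie between $F_{i-1}$ and $F_i$. So they belong to the chain, and $\cF^i$ is constant. Now apply Step 2 to the identity
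\[ g(\cF)=\sum_{i=1}^{b+1}g(\cF^i)-\sum_{i=1}^b\theta_0(F_i). \]

\medskip\noindent\emph{Step 4: a good $\cF$ with $g(\cF)\geq f(E)$ is constant.}
Choose $s$ so that $F=F(s)$ is minimal under inclusion. Let $\cF''$ be the image of $\cF$ in the bundle $\cV(E/F)$, and let $J$ be its image in the fibre at $s$. The image $I$ of $G'_s$ in $(E/F)_s$ is $0$-dimensional, and $J\subset\Phi'(I)$. Hence $u(J)\leq u(\Phi'I)\leq C_1$. Here we use $u>0$ if $0$ is not critical, and (4) if it is.

Let $\cG$ be the kernel of $\cF''\to J$. Its sections vanish at $s$, so $\cG\otimes\OO(s)$ is again a subsheaf of $\cV(E/F)$. Its preimage $\cF^\sharp\subset\cV(E)$ is good, because it agrees generically with $\cF+\cV(F)$. By additivity and Step 3,
\[ u(\rk\cF'')=g(\cF^\sharp)+g(\cF\cap\cV(F))-g(\cF)-\theta_0(F)+u(J)\leq C_2. \]
For general $t$, let $I_t\in\cI$ be the image of $G_t$ in $(E/F)_t$. Then $\Phi'(I_t)\subset\cF''_t$, with equality if $0$ is critical. So $u(\Phi'I_t)\leq C_2$, and $\dim I_t\leq0$ by \eqref{u}. Proposition \ref{restrict}(b) gives $F(t)\subset F$, and minimality gives $F(t)=F$. Together with Step 2, this proves the claim.

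\medskip\noindent\emph{Step 5: conclusion.}
For $a\gg0$, let $P$ consist of $P'\otimes\tau^*\OO(a)$ and $P'\otimes\tau^*\OO(a+1)$, joined by the two coordinates of $\PP^1$. Then $\Phi(E)=K_a\cV(E)$. Passing from $X'$ to $X$ multiplies the classes of the first set of vertices by $(a+1)-(a+1-e)[\OO(-m)]$, which gives (1). Lemma \ref{kronecker} gives (2).

For (3), take $z(V)=z'(V^0)-\sum_\nu(\rk V)_\nu$. On subrepresentations of $\Psi(N)$ both terms are non-positive, and they vanish together exactly on the $\Psi(N')$.

For (4), we have $u>0$, and we can write
\[ w(V)=\tfrac12u(V^0)+\tfrac12u(V^1)-\beta(\rk V),\qquad\beta=a(u-w')-\psi+\tfrac12u>0. \]
Put $\bar w(V)=-\beta(\rk V)+\ep z'(V^0)$ with $\ep>0$ small. Then $w-\bar w>0$ and $[\bar w]\in H\Lambda$. By the last assertion of Lemma \ref{kronecker}, the $\bar w$-maximisers come from the torsion subsheaves of $\cV(E)$ that maximise $z'$. These are described by (3) for $z'$.
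\end{proof}

\subsection{The Comparison Theorem}\label{sec-final}

We now allow terms $\theta_j$ with $j<0$, and we remove the ambiguity at points.

\begin{theorem}\label{compare}
Let $(p,\theta)$ be an admissible pair with $p(0)=0$, and let $\cB$ be a bounded collection in $\cA^p$. There are a flat projective morphism $\pi:Y\to X$, a representation $P$ of an acyclic quiver in vector bundles on $Y$, and an integral weight $w$, with the following properties. The classes $[R\pi_*P_\nu]$ span $\Lambda$. For every $E\in\cB$, the functor $\Phi=R\Gamma(P\otimes\pi^*(-))$ takes $E$ and its maximisers to representations in degree $0$. It induces an order-preserving bijection, satisfying \eqref{order}, from the maximisers of $E$ to the $w$-maximisers of $\Phi(E)$.
\end{theorem}

\begin{proof}
First omit the terms with $j<0$, and allow a real weight. If $0$ is not critical, apply Proposition \ref{induction}.

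If $0$ is critical, pass to $X\times\PP^1$, polarised by $\OO(1,1)$, and to the objects $\hat E=E\boxtimes\OO$. Put
\[ \hat p(0)=0,\quad\hat p(j+1)=p(j),\qquad\hat U_0=[\OO(0,-1)],\quad\hat U_{j+1}=U_j\cdot[\OO(0,-1)]. \]
This is an admissible pair for which $0$ is not critical. We have $\hat E\in\cA^{\hat p}$, $\hat\theta_{j+1}(\hat E)=(j+1)\theta_j(E)$ and $\hat\theta_0(\hat E)=0$. So it suffices to show that every maximiser of $\hat E$ is a pullback.

Let $G\subset\hat E$ be invariant under $PGL_2(k)$. For general $t$, and hence for all $t$, its restriction to $X\times\{t\}$ is a subobject $F\subset E$, independent of $t$. The objects $G/(G\cap\hat F)$ and $\hat F/(G\cap\hat F)$ have invariant supports that miss a general fibre. So $G=\hat F$.

This applies to the smallest and the largest maximisers of $\hat E$, which exist by Lemma \ref{max}. In particular, pullback preserves semistability. Semistable objects form an abelian category, which has finite length by the same lemma. If $N$ is stable, then the socle of $\hat N$ is invariant, so it equals $\hat N$. Since $\operatorname{End}(\hat N)=k$, the object $\hat N$ is stable. It follows that every maximiser of $\hat E$ is an iterated extension of pullbacks. Pullback is fully faithful on derived categories, so such an extension is a pullback.

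Finally, choose weights $w_j$ of class $\theta_j$ for $j<0$, and replace $w$ by $w+\ep w_{-1}+\ep^2w_{-2}+\cdots$ with $\ep>0$ small. Only finitely many dimension vectors occur. So the new weight has the required maximisers, and the same is true of a suitable integral weight.
\end{proof}

\section{Boundedness and Semistable Reduction}

\subsection{Boundedness}

Let $E\in\cS$, let $j\geq1$ be critical, and put $h=p(j)$. Raising the value $p^+(j)$ to $h+1$ gives a perversity $q$. Let
\[ 0\to E^\sharp\to E\to E^\flat\to0,\qquad E^\sharp\in D^{\leq q-1},\quad E^\flat\in D^{\geq q}, \]
be the corresponding truncation. Both $E^\sharp$ and $E^\flat$ lie in $\cS$. The local conditions show that $T_j(E)=\cH^h(E^\sharp)$ is zero or pure of dimension $j$. They also show that $\cH^{h+1}(E^\sharp)$ has dimension at most $j-2$, and that the other cohomology sheaves have dimension less than $j-2$.

For sheaves $K$ of dimension at most $j$, we have $\Hom(K,T_j(E))=\Hom(K[-h],E)$. So $T_j$ is left exact. Let $\cS_C\subset\cS$ consist of the objects with $\mu_{\max}(T_j(E))\leq C$ for all critical $j\geq1$. It is closed under extensions, and under passing to the first term of a short exact sequence in $\cS$.

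There is a constant $C_\theta$ such that
\begin{equation}\label{ctheta}
E\in\cS\text{ and }\theta\leq0\text{ on all subobjects of }E\quad\Longrightarrow\quad E\in\cS_{C_\theta}.
\end{equation}
Indeed, let $T'\subset T_j(E)$ be saturated. Pure sheaves are Cohen--Macaulay in codimension one. So the image of $T'[-h]$ in $E^\sharp$ agrees with $T'[-h]$ outside dimension $j-2$. Thus $\theta_{j-1}(T'[-h])\leq0$, and \eqref{lead} bounds $\mu(T')$.

Say that a complex has \emph{depth $>b$} if its local cohomology at all closed points vanishes in degrees at most $b$.

\begin{lemma}\label{kleiman}
Let $G$ range over a collection of complexes on $\PP^N$, each with a hyperplane $D$, such that the $G_D$ are bounded. Suppose that $G$ lies in degrees at most $b+1$, that $G_D$ lies in degrees at most $b$, and that both have depth $>b$. Then $(-1)^b\chi(G)$ is bounded above. If $\chi(G)$ is bounded, so is the collection.
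\end{lemma}

\begin{proof}
By Serre vanishing and duality, there is a uniform $t_0$ such that $H^i(G_D(t))=0$ when $i>b$ and $t\geq t_0$, and also when $i\leq b$ and $t\leq-t_0$. For each $G$, the groups $H^i(G(t))$ vanish when $i>b+1$ and $t\gg0$, and when $i\leq b$ and $t\ll0$. The long exact sequences make these vanishings uniform. They then bound $\sum_{i\neq b+1}h^i(G(t))$ for each $t$. This gives the first assertion. If $\chi(G)$ is bounded, then $h^{b+1}(G(t))$ is bounded too, and Beilinson's resolution shows that the collection is bounded.
\end{proof}

\begin{pro}[Boundedness]\label{bounded}
The objects of $\cS_C$ with a fixed Hilbert polynomial are bounded. In particular, the semistable objects of class $v$ are bounded.
\end{pro}

\begin{proof}
Let $\iota:X\hookrightarrow\PP^N_S$ be the embedding, with ideal sheaf $I$. The fibre of $L\iota^*\iota_*E\to E$ pushes forward to $\iota_*E\otimes^LI[1]$, which lies in $D^{\leq p-1}$. So $E$ is a perverse truncation of $L\iota^*\iota_*E$, and it suffices to bound $\iota_*E$.

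A subscript $i$ will denote restriction to $i$ general hyperplanes. We prove by descending induction on $i$ that the $E_i$ are bounded on $\PP^N$. By (P3), $E_i$ lies in degrees at most $p^-(i)$ and has depth $>p^+(i)-1$. Its Euler characteristic is fixed. Suppose the $E_j$ are bounded. If $j$ is not critical, Lemma \ref{kleiman} with $b=p^-(j)$ bounds the $E_{j-1}$.

Let $j$ be critical, and put $h=p(j)$ and $T=T_j(E)$. By (P3), $E^\sharp_j$ and $E^\flat_j$ are perverse truncations of $E_j$, so they are bounded. In particular $a_j(T)$ is bounded, and $a_{j-1}(T)\leq Ca_j(T)$ is bounded above. Thus $(-1)^h\chi(E^\sharp_{j-1})$ is bounded above. So is $(-1)^h\chi(E^\flat_{j-1})$, by Lemma \ref{kleiman} with $b=h$. Their sum is fixed, so both are bounded. Hence $a_{j-1}(T)$ is bounded, and so are the $E^\flat_{j-1}$.

If $j\geq2$, a second application of the lemma with $b=h$ bounds $(-1)^h\chi(E^\flat_{j-2})$ from above. Therefore $a_{j-2}(T)\geq(-1)^ha_{j-2}(E^\sharp)$ is bounded below.

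Let $\rho$ be a finite linear projection of the support of $T$ to $\PP^j$. By Lemma \ref{bog} and (L2), the sheaves $(\rho_*T)^{\vee\vee}$ are bounded; for $j=1$ this follows from the splitting of bundles on $\PP^1$. So the restriction of $\rho_*T$ to a general line has one of finitely many splitting types. By semicontinuity, this bounds the cohomology of each twist of $E^\sharp_{j-1}$. Hence the $E^\sharp_{j-1}$ are bounded, and so are the $E_{j-1}$.

The last assertion follows from Lemma \ref{hearts} and \eqref{ctheta}.
\end{proof}

\subsection{Semistable Reduction}

Let $R$ be a complete discrete valuation ring over $S$, with algebraically closed residue field and with field of fractions $K$. A subscript $0$ now denotes the derived central fibre.

Let $E\in D^b(X_R)$ with $E_0\in\cA^p$, and let $F\subset E_0$. The \emph{elementary modification along $F$} is the fibre $E'$ of the map from $E$ to the pushforward of $E_0/F$. The central fibre of this pushforward has perverse cohomology $E_0/F$ in degrees $-1$ and $0$. As in \cite[Proposition 2.1]{Lo2}, we therefore get $E'_0\in\cA^p$ and an exact sequence
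\begin{equation}\label{modif}
0\to E_0/F\to E'_0\to F\to0.
\end{equation}

\begin{pro}[Semistable reduction]\label{langton}
Every geometrically semistable $E_K\in D^b(X_K)$ extends to an object of $D^b(X_R)$ with semistable central fibre.
\end{pro}

\begin{proof}
Take any extension $E\in D^b(X_R)$. We first arrange that $E_0\in\cS$. By Nakayama's lemma, this amounts to two conditions at each point of $X_0$, of dimension $j$ say. The stalk of $E$ must lie in degrees at most $p^-(j)$, and that of its relative dual $\DD E$ must lie in degrees at most $-j-p^+(j)$.

Suppose that both conditions hold in dimensions greater than $j$. The support of $\tau^{>p^-(j)}E$ has generic fibre of dimension less than $j$. So its horizontal components meet $X_0$ in a set $Z$ of dimension less than $j$. Away from $Z$, this complex is the direct sum of a horizontal part and a part $N$ supported on $X_0$. Replace $E$ by an extension across $Z$ of the fibre of $E\to N$. This achieves the first condition in dimension $j$, and changes nothing on $X_K$ or at points of $X_0$ of larger dimension.

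Now do the same for $\DD E$. At a point of dimension $j$, this replaces $E$ by the cone of a map $\DD N\to E$, where $\DD N$ lies in degrees at most $p^+(j)\leq p^-(j)+1$. So the first condition persists. By descending induction we obtain $E_0\in\cS$. Choose $C\geq C_\theta$ with $E_0\in\cS_C$.

If $E_0$ is not semistable, modify along a maximiser $F$. The function $\theta$ is non-negative on the quotients of $F$ and non-positive on the subobjects of $E_0/F$. By (P1), both objects lie in $\cS$. The first lies in $\cS_C$ by left exactness, and the second by \eqref{ctheta}. So $E'_0\in\cS_C$ by \eqref{modif}.

Suppose the process never stops. The central fibres are bounded by Proposition \ref{bounded}. Apply Theorem \ref{compare} over $R$ to them and to the geometric generic fibre; no base change is needed, since $R$ is strictly henselian. Each $\Phi(E)$ is then a lattice in the semistable representation $\Phi(E_K)$, and $\Phi(E')$ is the preimage of $\Phi(F)$ in $\Phi(E)$.

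By \cite{Kin}, some semi-invariant is nonzero at $\Phi(E_K)$, and we may take it to have coefficients in $R$. Its value is a nonzero element of the $R$-module
\[ \bigotimes_\nu\det\Phi_\nu(E)^{-bw_\nu}\qquad(b>0), \]
for every one of our lattices. Each modification lowers the valuation of this element by $b\,w(\Phi F)>0$. This is a contradiction.
\end{proof}

\section{Moduli Spaces of Semistable Objects}

Lieblich \cite{Lie} showed that relatively perfect complexes with no negative self-extensions form an algebraic stack, locally of finite presentation over $S$. Having fibres in $\cA^p$ is an open condition. Indeed, it bounds the fibre dimensions of the supports of $\tau^{\geq i}E$ and $\tau^{\geq i}\DD E$, and these supports commute with base change.

\begin{proof}[Proof of Theorem \ref{main}]
Shift so that $p(0)=0$. Apply Theorem \ref{compare} to the fibres of a family of finite type in $\cA^p$. Then $\Phi$ turns the family into a representation in vector bundles, and a fibre is semistable exactly when its image is. So semistability is open. The stack $\MM$ is of finite type by Proposition \ref{bounded}, and universally closed by Proposition \ref{langton}. This proves (1).

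For (2), apply Theorem \ref{compare} to the semistable objects of classes $v$, $2v$ and $3v$. Let $\Rep$ be the space of representations with the dimension vector determined by $v$, and let $\mathbf{G}$ be the product of general linear groups acting on it. We obtain a morphism
\[ \Phi:\MM\to[\Rep^{w\text{-ss}}/\mathbf{G}]. \]
The bijection on maximisers shows that it preserves stability and Jordan--H\"older filtrations.

Let $E$ be semistable of class $v$, and $E'$ semistable of class $v$ or $2v$. Morphisms $E\to E'$ correspond, through their graphs, to the maximisers of $E\oplus E'$ that are complementary to $E'$. The same holds for representations, so $\Hom(E,E')=\Hom(\Phi E,\Phi E')$. Hence $\Phi$ is injective on isomorphism classes of geometric points, and is an isomorphism on automorphism group schemes. Taking for $E'$ a self-extension of $E$ shows that $\Phi$ is injective on the tangent space $\Ext^1(E,E)$. Thus $\Phi$ is representable, radicial and unramified. So it is a monomorphism.

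To see that it is a closed immersion, we check the valuative criterion. Let $R$ be as in Proposition \ref{langton}. Let $E_K$ be semistable, and let $V\subset\Phi(E_K)$ be a lattice with semistable reduction. Choose a semistable extension $E$ of $E_K$, scaled so that $V\subset\Phi(E)$. If the inclusion is strict, the image of $V_0\to\Phi(E_0)$ is a proper subrepresentation of weight zero. It therefore equals $\Phi(F)$ for a maximiser $F$. By \eqref{modif}, the modification $E'$ along $F$ has semistable central fibre, and $V\subset\Phi(E')\subsetneq\Phi(E)$. After finitely many steps we reach $V=\Phi(E)$. This proves (2).

Since $Q$ is acyclic, the stack $[\Rep^{w\text{-ss}}/\mathbf{G}]$ has a projective adequate moduli space. Its geometric points are the S-equivalence classes, and a power of $L=\bigotimes\det(V_\nu)^{-w_\nu}$ descends to an ample line bundle on it \cite{Kin,Ses,BDF}. A closed substack then has an adequate moduli space that is finite over this one and injective on geometric points \cite[Lemma 5.2.11, Theorems 5.3.1 and 6.3.3]{Alp}. After the base change, $\MM$ therefore has the projective adequate moduli space $\operatorname{Proj}\bigoplus_bH^0(\MM,L^b)$. Its points are the S-equivalence classes by (2). The stable locus of the quiver stack is a $\mathbb{G}_m$-gerbe, which gives the last assertion of (3).

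It remains to descend to the original base. The pullback of $L$ to $\MM$ is the determinant of cohomology attached to $[w]$. This class is a rational polynomial in the vector bundles that generate $\Lambda$. So a power of $L$ is defined on $\MM$ over the original $S$. Let $M$ be the relative $\operatorname{Proj}$ of its section ring. The formation of $M$ commutes with flat base change, and the assertions of (3), including relative ampleness, can be checked after a surjective \'etale base change. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{dtpt}]
For $j=0,1,2$, put
\[ \eta_j=H^jU-\frac{v(H^jU)}{v(H^3U)}H^3U. \]
For the class $v$, Gieseker semistability twisted by $U$ is defined by $\eta_2x^2+\eta_1x+\eta_0$. After a shift by $[-1]$, PT-semistability is defined by $\eta_2x^2+\eta_1x-\eta_0$. In dimensions $0,\dots,3$, the perversities $(p^-;p^+)$ are $(0,0,0,0;\,1,1,1,0)$ in the first case and $(1,0,0,0;\,2,1,1,0)$ in the second. By Lemma \ref{hearts}, both conditions can be tested in $\cA^p$ with $p=(1,0,0,0,-1,-1,\dots)$.

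This perversity and $\theta=\eta_2x^2+\eta_1x$ form an admissible pair, with $U_0=U_3=0$ and $U_j=-1$ for $j>3$. The proof above presents its semistable objects of class $v$ as $[A^{w\text{-ss}}/\mathbf{G}]$, for a closed invariant subscheme $A\subset\Rep$. Choose a weight $w_0$ with $w_0\circ\Phi=\eta_0$. Replace it by a rational weight with the same signs on the finitely many relevant dimension vectors.

For small $\ep>0$, a point of $A$ is $(w\pm\ep w_0)$-semistable exactly when it is $\Phi(E)$ for a $\theta$-semistable object $E$ with $\pm\eta_0\leq0$ on all maximisers. For the upper sign, this says that $E$ is a Gieseker-semistable sheaf. For the lower sign, it says that $E[1]$ is PT-semistable. The inclusions of the two loci in $A^{w\text{-ss}}$ induce the morphisms to the quotient defined by $w$.
\end{proof}

\end{document}
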